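\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{geometry}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{defi}[equation]{Definition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}

\newcommand{\bM}{\overline{\mathcal{M}}}
\newcommand{\bY}{\overline{Y}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\K}{\mathsf{K}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Ext}{Ext}

\title[Homotopy groups and $L^2$-Betti numbers]{Homotopy groups and $L^2$-Betti numbers of\\ wonderful compactifications}
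\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The homology of the wonderful compactification $\bM(\Gamma)$ of a graphic arrangement is known over both $\CC$ and $\RR$. We compute invariants that lie beyond homology.

First, for a chordal graph we express all integral homotopy groups of the complex points through homotopy groups of spheres. We also show that the homotopy fibre of the forgetful map $\bM_{0,n+1}\to\bM_{0,n}$ is a wedge of spheres.

Second, we prove the Singer conjecture, in every dimension, for the real loci of three classes of compactifications: those of chordal graphs, the maximal models of all real arrangements, and the models of simplicial arrangements with flag chambers. This covers $\bM_{0,n}(\RR)$ and determines the $L^2$-Betti numbers of the cactus groups of all finite Coxeter groups. The main tool is a degeneration in characteristic $2$, which bounds the homology growth of a tiled manifold by that of the reflection groups of its tiles.
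\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

\subsection{Motivation}
A connected graph $\Gamma$ defines a hyperplane arrangement and a wonderful compactification $\bM(\Gamma)$ of its complement~\cite{DCP}. The complete graph $\K_n$ gives the Deligne--Mumford space $\bM_{0,n+1}$, and the complete multipartite graphs $\K_{(1^n,m)}$ give the extended Losev--Manin spaces. Khoroshkin and Lyskov~\cite{KL} used contractads to describe the homology of the complex and real points of these varieties. In particular they computed the polynomial
\[
P_\Gamma(q)=\sum_i \dim H^{2i}(\bM_\CC(\Gamma))\,q^i .
\]

What one would like to understand next is the homotopy type. The complex points are simply connected, so the basic invariants are the homotopy groups. The Koszul property of the cohomology ring, conjectured in~\cite{KL}, is the standard way to compute them rationally. The real locus is often aspherical, so one asks instead about its universal cover and its finite covers. The rational homotopy type of $\bM_{0,n}(\RR)$ was found in~\cite{KW}, but it does not answer this question.

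We treat both problems. For a chordal graph, that is, a graph without induced cycles of length at least four, both answers are read off from $P_\Gamma$.

\subsection{Homotopy groups of the complex points}
Dotsenko~\cite{Dot} proved that the cohomology ring of $\bM_{0,n}$ is Koszul and deduced the rational homotopy groups. Coron~\cite{Cor} extended the Koszul property to chordal graphs. We obtain the integral homotopy groups.

\begin{theorem*}[Corollary~\ref{cor:groups}, Theorem~\ref{thm:fibre}]\hfill\break
\begin{itemize}
\item Let $\Gamma$ be a connected chordal graph, and define integers $d_j$ by
$P_\Gamma(-t)=\prod_{j\geq 2}(1-t^{j-1})^{d_j}$. Then
\[
\Omega\bM_\CC(\Gamma)\simeq\prod_{j\geq2}(\Omega S^j)^{d_j},
\qquad
\pi_k(\bM_\CC(\Gamma))\cong\bigoplus_{j\geq 2}\pi_k(S^j)^{\oplus d_j}.
\]
\item The homotopy fibre of the forgetful map $\bM_{0,n+1}(\CC)\to\bM_{0,n}(\CC)$ is a wedge of spheres.
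\end{itemize}
\end{theorem*}

For the surface $\bM_{0,5}$, loop space decompositions are known from the study of four-manifolds~\cite{BB,BT}. The first statement has a short proof, which combines the Koszul property with a theorem of Stanton~\cite{Sta}. The second is a compact counterpart of the Fadell--Neuwirth fibration, although the forgetful map itself is not a fibration.

\subsection{The Singer conjecture for the real locus}
The Singer conjecture predicts that the $L^2$-Betti numbers $b^{(2)}_k$ of a closed aspherical $d$-manifold vanish for $k\neq d/2$; see~\cite[Ch.~11]{LuckBook}. Real wonderful compactifications are a classical source of aspherical manifolds, due to Davis, Januszkiewicz and Scott~\cite{DJS,DJS2}. They are tiled by simple polytopes, called chambers.

\begin{theorem*}[Theorem~\ref{thm:singer}, Corollary~\ref{cor:cactus}]
Let $X$ be the real locus, of dimension $d$, of one of the following varieties:
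\begin{itemize}
\item[(a)] $\bM(\Gamma)$, for a connected chordal graph $\Gamma$;
\item[(b)] the maximal wonderful model of an arbitrary real arrangement;
\item[(c)] a wonderful model of a simplicial arrangement whose chambers are flag polytopes, for example the minimal model of an irreducible finite Coxeter group.
\end{itemize}
Then $X$ is aspherical and $b_k^{(2)}(X)=0$ for $k\neq d/2$. More strongly, $X$ has a residual tower of regular covers $X_i$ of $2$-power degree with
\[
\lim_{i\to\infty}\frac{\dim H_k(X_i;\FF_2)}{\deg(X_i\to X)}=0\qquad\text{for }k\neq d/2 .
\]
In particular, the only nonzero $L^2$-Betti numbers of the cactus groups $J_n$, $n\geq2$, are
\[
b^{(2)}_m(J_{2m+2})=\frac{1}{2^{2m+1}(m+1)}\binom{2m}{m}.
\]
\end{theorem*}

The closest earlier results are the following.
\begin{itemize}
\item The conjecture is known in dimension at most four for right-angled Coxeter groups~\cite{DO} and for manifolds with hierarchies~\cite{OS}.
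\item Avramidi, Okun and Schreve~\cite{AOS2} found conditions under which vanishing for right-angled Coxeter groups survives an edge subdivision. They proved the conjecture for barycentric subdivisions of the boundary of a simplex and of odd-dimensional spheres. The induction along edge subdivisions in \S\ref{sec:blowups} and Proposition~\ref{prop:cubes} is a mod $2$ relative of their method.
\item The analogue of the conjecture for homology growth modulo odd primes is false in general~\cite{AOS1}.
\item The sign of the Euler characteristic that our theorem implies also follows from $\gamma$-positivity~\cite{Vol,CFL}.
\end{itemize}

The new ingredient for (c) is Theorem~\ref{thm:cut}. The fundamental groups in question are not reflection groups, because the tiles are glued with a twist. We remove the twist by a degeneration of the coefficient sheaf.

We do not treat all graphs. For every complete multipartite graph, and hence for all modular compactifications of~\cite{KL}, we construct a tower with the displayed homology growth (Theorem~\ref{thm:reducible}). If the graph is not chordal, we do not know that this tower is residual, and we make no claim about $L^2$-Betti numbers.

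\subsection{Structure of the paper}
In \S\ref{sec:towers} we recall wonderful compactifications and factor the removal of a hyperplane into blow-ups of codimension two. In \S\ref{sec:complex} we study the complex points. In \S\ref{sec:real} we estimate homology growth under blowing up (\S\ref{sec:blowups}) and under cutting (\S\ref{sec:cut}), and deduce the Singer conjecture (\S\ref{sec:singer}). The last two sections are independent of each other.

\tableofcontents

\section{Wonderful compactifications and towers of blow-ups}\label{sec:towers}
This section contains the geometry that is common to the complex and real cases. The ground field is $\CC$ or $\RR$.

\subsection{Building sets and graphs}
An \emph{arrangement} is a finite set $E$ of pairwise non-proportional nonzero linear forms on a vector space $V$ that span $V^*$. A \emph{flat} is a subset $F\subset E$ containing every element of $E$ in its span. We write $\rk F$ for the dimension of the span, $H_F\subset V$ for the common kernel, and $F\vee G$ for the smallest flat containing $F\cup G$.

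A \emph{building set} is a set $\G$ of nonempty flats, containing $E$, with the following property: every flat is the disjoint union of the maximal members of $\G$ that it contains, and its rank is the sum of their ranks. These members are its \emph{factors}. It follows that
\begin{equation}\label{eq:join}
F,G\in\G,\quad F\cap G\neq\varnothing\quad\Longrightarrow\quad F\vee G\in\G .
\end{equation}
A subset of $\G\setminus\{E\}$ is \emph{nested} if no antichain in it with at least two members has its join in $\G$. We call $\G$ \emph{flag} if every pairwise nested set is nested.

For $F\in\G$, let $\G|_F$ be the building set of members contained in $F$. For a flat $K\neq E$, let $\G/K$ be the building set, on the arrangement induced on $H_K$, given by the flats $G\vee K\neq K$ with $G\in\G$.

The \emph{wonderful model} $\bY(\G)$ is the closure of the projective complement of the arrangement in $\prod_{G\in\G}\PP(V/H_G)$. We use the following results of~\cite{DCP}.
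\begin{itemize}
\item[(W1)] $\bY(\G)$ is smooth of dimension $\rk E-1$. Its boundary has normal crossings, with smooth components $D_G$ for $G\in\G\setminus\{E\}$. A set of components has a common point exactly when it is nested.
\item[(W2)] $D_F\cong\bY(\G|_F)\times\bY(\G/F)$. For an incomparable nested pair,
\[
D_F\cap D_G\cong\bY(\G|_F)\times\bY(\G|_G)\times\bY(\G/(F\vee G)).
\]
The other components cut out the boundary components of these products.
\item[(W3)] For $F\in\G\setminus\{E\}$, the ideal of $\PP(H_F)$ generates on $\bY(\G)$ the ideal of the divisor $\sum_{F\subset G\neq E}D_G$.
\end{itemize}

\begin{example}
The \emph{maximal} building set consists of all nonempty flats. Its nested sets are chains, so it is flag.

For a connected graph $\Gamma$, take the forms $x_u-x_v$ indexed by the edges. A \emph{tube} is a set of vertices inducing a connected subgraph. We identify a tube with at least two vertices with its set of edges. These tubes form a building set, whose model is $\bM(\Gamma)$. Tubes are nested when any two are comparable or have no common vertex, so this building set is flag too. Restriction and contraction correspond to the induced graph $\Gamma|_S$ and the contracted graph $\Gamma/S$.
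\end{example}

\subsection{Removing a hyperplane}
Assume $\rk E\geq2$. An element $e$ of a flat $K$ is a \emph{coloop} of $K$ if $\rk(K\setminus e)<\rk K$. For graphs, this means that $e$ is a bridge.

\begin{defi}
An element $e\in E$ is \emph{removable} if $K\setminus e\in\G$ for every $K\in\G$, other than $\{e\}$, of which $e$ is a coloop. The flats $K\neq\{e\},E$ of this kind are called \emph{exceptional}.
\end{defi}

Let $e$ be removable. The nonempty sets $G\setminus e$, for $G\in\G$, form a building set $\G\setminus e$ on $E\setminus e$. List the exceptional flats as $K_1,\dots,K_m$ with non-increasing ranks, and put
\[
F_i=K_i\setminus e,\qquad \G_i=\G\setminus\{K_{i+1},\dots,K_m\}.
\]
The choice of order gives two properties:
\begin{equation}\label{eq:order}
\begin{gathered}
\text{every member of $\G$ of rank greater than $\rk K_i$ lies in $\G_{i-1}$;}\\
\text{the only $G\in\G_{i-1}$ with $e\in G\subset K_i$ is $\{e\}$.}
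\end{gathered}
\end{equation}
By the second property each $\G_i$ is a building set: a factor $K_j$ with $j>i$ is replaced by the two factors $F_j$ and $\{e\}$.

The tower below is familiar for $\bM_{0,n}$ (compare~\cite{Keel}) and for maximal building sets~\cite{BHMPW}.

\begin{prop}\label{prop:tower}
Let $e$ be removable.
\begin{itemize}
\item[(i)] If $e$ is not a coloop of $E$, then $\bY(\G_0)=\bY(\G\setminus e)$, with one additional boundary component $D_e$. Otherwise $\bY(\G_0)$ is a $\PP^1$-bundle over $\bY(\G\setminus e)$ with disjoint sections $D_e$ and $D_{E\setminus e}$.
\item[(ii)] $\bY(\G_i)$ is the blow-up of $\bY(\G_{i-1})$ along
\[
Z_i=D_{F_i}\cap D_e\cong\bY(\G|_{F_i})\times\bY(\G/K_i).
\]
\item[(iii)] Suppose that $\G$ is flag. If two other boundary components of $\bY(\G_{i-1})$ meet $Z_i$ and meet each other, then they meet inside $Z_i$.
\end{itemize}
\end{prop}

\begin{proof}
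(i) The space $\PP(V/H_e)$ is a point. In the first case the remaining factors $\PP(V/H_G)$, $G\in\G_0$, are those that define $\bY(\G\setminus e)$. In the second case there is one more factor, $\PP(V)$. Then $\bY(\G_0)$ is the pullback of the $\PP^1$-bundle obtained by blowing up the point $\PP(H_{E\setminus e})$ of $\PP(V)$.

(ii) Write $K=K_i$ and $F=F_i$. The variety $\bY(\G_i)$ is the blow-up of the ideal generated by the forms in $K$. By (W3), this ideal is an invertible ideal times $\mathcal O(-A)+\mathcal O(-B)$, where
\[
A=\sum_{G\supset F,\ e\notin G}D_G,\qquad B=\sum_{G'\ni e,\ G'\not\supset F}D_{G'}
\]
and the sums run over $\G_{i-1}$. Suppose that a component $D_G$ of $A$ meets a component $D_{G'}$ of $B$. The flats $G$ and $G'$ are incomparable, so $G\vee G'\notin\G_{i-1}$. On the other hand $G\vee G'=G\vee K\vee G'\in\G$ by~\eqref{eq:join}. Now~\eqref{eq:order} gives first $G\vee G'=K$, and then $G=F$ and $G'=\{e\}$. Hence $A\cap B=D_F\cap D_e$ as schemes.

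The product formula is (W2). Indeed $\G_{i-1}|_F=\G|_F$, and $\G_{i-1}/K=\G/K$ because $K_j\vee K=F_j\vee K$ for all $j$.

(iii) Let $G,G'$ index the two components. We first check that $\{G,G',K\}$ is pairwise nested in $\G$.

If $G$ is incomparable with $K$, then $G\vee K$ is the join of an antichain of at least two members of the nested set $\{G,F,\{e\}\}$. So it is not in $\G_{i-1}$, and by~\eqref{eq:order} it is not in $\G$. The same holds for $G'$. If $G,G'$ are incomparable and $G\vee G'\in\G$, then $G\vee G'=K_j$ for some $j\geq i$. The coloop $e$ of $K_j$ must lie in $G$ or in $G'$, which contradicts~\eqref{eq:order}.

Since $\G$ is flag, $\{G,G',K\}$ is nested in $\G$. Suppose that an antichain $\tau\subset\{G,G',F,\{e\}\}$ with at least two members has join $J\in\G_{i-1}$. Then $\tau$ contains $G$, $G'$ and at least one of $F,\{e\}$. So neither $G$ nor $G'$ contains $K$. Also $G\vee G'\vee K=J\vee K\in\G$ by~\eqref{eq:join}. As $\{G,G',K\}$ is nested, this forces $G,G'\subset K$, and hence $G,G'\subset F$ by~\eqref{eq:order}. Therefore $\tau=\{G,G',\{e\}\}$ and $e\in J\subset K$, again contradicting~\eqref{eq:order}.
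\end{proof}

\subsection{Examples}
\begin{defi}
A building set $\G$ is \emph{reducible} if $\rk E=1$, or if $\G$ is flag and has a removable element $e$ such that $\G\setminus e$ and all $\G|_{F_i}$ and $\G/K_i$ are reducible.
\end{defi}

\begin{prop}\label{prop:examples}
Maximal building sets are reducible. So are the building sets of connected chordal graphs and of connected complete multipartite graphs.
\end{prop}

\begin{proof}
We use induction on $|E|$. For a maximal building set every element is removable, and the three operations give maximal building sets.

A chordal graph has a \emph{simplicial} vertex $v$, one whose neighbours are pairwise adjacent. Let $e$ be an edge at $v$. If $e$ is a bridge of a tube, then $v$ is a leaf of that tube, since otherwise $e$ lies on a triangle. So $e$ is removable. Deleting $e$ (together with $v$, if $v$ is a leaf of the graph), restricting to a tube and contracting a tube all preserve chordality.

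For the last case, consider the larger class of connected graphs with a vertex $v$ whose deletion leaves a complete multipartite graph, possibly without edges. Let $e=(v,a)$ be a bridge of a tube. Suppose that in this tube $v$ has a neighbour $x\neq a$ and $a$ has a neighbour $y\neq v$. Then $x$ is adjacent to neither $a$ nor $y$, so all three lie in the same part. This is impossible because $a$ and $y$ are adjacent. Thus $e$ is removable. The class is preserved by deleting $e$ (and a resulting isolated vertex), by restricting to a tube, and by contracting a tube that contains $v$.
\end{proof}

\begin{corollary}\label{cor:forget}
Let $v$ be a simplicial vertex of a connected graph $\Gamma$ with at least three vertices. The forgetful map $\bM(\Gamma)\to\bM(\Gamma\setminus v)$ factors as
\[
\bM(\Gamma)=Y_r\to\dots\to Y_1\to Y_0\to\bM(\Gamma\setminus v).
\]
Here $Y_0$ is a $\PP^1$-bundle, and each $Y_i\to Y_{i-1}$ is the blow-up of a smooth centre of codimension two that maps isomorphically onto a boundary component of $\bM(\Gamma\setminus v)$.
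\end{corollary}

\begin{proof}
Let $a_1,a_2,\dots$ be the neighbours of $v$. Add the edges $(v,a_j)$ to $\Gamma\setminus v$ one at a time, and apply Proposition~\ref{prop:tower} at each step. Only the first edge is a coloop. At step $j$ the exceptional tubes are $S\cup\{v\}$, where $S$ is a proper tube of $\Gamma\setminus v$ with at least two vertices that contains $a_j$ and none of $a_1,\dots,a_{j-1}$. Since $v$ is simplicial, contracting $S\cup\{v\}$ gives the graph $(\Gamma\setminus v)/S$. So the centre is $\bM(\Gamma|_S)\times\bM((\Gamma\setminus v)/S)$, and the projection identifies it with $D_S$.
\end{proof}

\section{Homotopy groups of the complex points}\label{sec:complex}
In this section all varieties are complex, and homology has integer coefficients unless a field is named.

\subsection{Loop spaces}
Let $\mathcal P$ be the class of $H$-spaces that are homotopy equivalent to a finite type product of spheres and of loop spaces of simply connected spheres. Stanton~\cite[Th.~3.10]{Sta} proved that $\mathcal P$ is closed under retracts.

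We will also use the following consequence of Whitehead's theorem. A simply connected space whose reduced homology is free, of finite type and spanned by spherical classes is a wedge of spheres.

\begin{theorem}\label{thm:loops}
Let $X$ be a simply connected finite complex with torsion-free homology. Assume that for every prime field $\Bbbk$ the algebra $H^\bullet(X;\Bbbk)$ is generated in degree $2$ and is Koszul. Put $P(q)=\sum_i \dim H^{2i}(X;\QQ)q^i$. Then $H_\bullet(\Omega X)$ is torsion-free and generated as a ring in degree $1$, and
\[
\Omega X\simeq\prod_{j\geq2}(\Omega S^j)^{d_j},\qquad\text{where}\quad P(-t)=\prod_{j\geq2}(1-t^{j-1})^{d_j}.
\]
\end{theorem}

\begin{proof}
Put $A=H^\bullet(X;\Bbbk)$, and consider the multiplicative Eilenberg--Moore spectral sequence from $\Ext_A(\Bbbk,\Bbbk)$ to $H_\bullet(\Omega X;\Bbbk)$. By the Koszul property, $\Ext^s$ lies in total degree $2s-s=s$. A differential raises $s$ and lowers the total degree, so all differentials vanish. There is no extension problem, since each total degree contains a single $s$. Thus $H_\bullet(\Omega X;\Bbbk)$ is the Koszul dual algebra of $A$. It is generated in degree $1$, and its Hilbert series is $1/P(-t)$.

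This series does not depend on $\Bbbk$, so $H_\bullet(\Omega X)$ is torsion-free. It is generated in degree $1$, because this holds modulo every prime.

A product of $s$ classes of degree $1$ is the image of the fundamental class of a torus $(S^1)^s$. That class becomes spherical after one suspension. Hence $\Sigma\Omega X$ is a wedge of spheres, and $\Omega\Sigma\Omega X\in\mathcal P$ by the Hilton--Milnor theorem. The space $\Omega X$ is a retract of $\Omega\Sigma\Omega X$, so $\Omega X\in\mathcal P$.

The only spheres that can occur as factors are the $H$-spaces $S^1,S^3,S^7$. For $k=1,3,7$ we have $\Omega S^{k+1}\simeq S^k\times\Omega S^{2k+1}$, so we may first assume that $\Omega S^2,\Omega S^4,\Omega S^8$ do not occur. Let $L=\pi_\bullet(\Omega X)\otimes\CC$. For these three values of $k$, the number of factors $S^k$ is then $\dim L_k$, and the number of factors $\Omega S^{2k+1}$ is $\dim L_{2k}$.

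The enveloping algebra $U(L)=H_\bullet(\Omega X;\CC)$ has finite global dimension, because it is Koszul dual to a finite-dimensional algebra. A nonzero $x\in L_k$ with $[x,x]=0$ would generate an exterior algebra over which $U(L)$ is free, and this is impossible. So the quadratic map $L_k\to L_{2k}$, $x\mapsto[x,x]$, vanishes only at the origin. Therefore $\dim L_{2k}\geq\dim L_k$, and every factor $S^k$ can be combined with a factor $\Omega S^{2k+1}$ into $\Omega S^{k+1}$.

Now $\Omega X$ is a product of spaces $\Omega S^j$. Comparing Poincar\'e series gives their multiplicities.
\end{proof}

\begin{corollary}\label{cor:groups}
Theorem~\ref{thm:loops} applies to $\bM_\CC(\Gamma)$ for every connected chordal graph $\Gamma$. In particular
$\pi_k(\bM_\CC(\Gamma))\cong\bigoplus_j\pi_k(S^j)^{\oplus d_j}$ for all $k\geq 1$.
\end{corollary}

\begin{proof}
The variety is smooth, projective and rational, so it is simply connected. Its cohomology is torsion-free and generated in degree $2$~\cite{DCP}. The integral cohomology ring has a quadratic Gr\"obner basis, by~\cite{Dot} for complete graphs and by~\cite{Cor} for chordal graphs. So it is Koszul over every field.
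\end{proof}

\begin{example}
For $\bM_{0,6}$ we have $P=1+16q+16q^2+q^3$. This gives $d_2=16$, $d_3=104$ and $d_4=1105$. Hence $\pi_3=\ZZ^{120}$ and $\pi_4=\ZZ^{1105}\oplus(\ZZ/2)^{120}$.
\end{example}

\subsection{The homotopy fibre of the forgetful map}
Let $\Gamma=\K_{(1^n,m)}$ with $n,m\geq1$ and $n+m\geq3$. It has $n$ vertices adjacent to all others, and $m$ pairwise non-adjacent vertices. Let $v$ be one of the latter. For $m=1$ the map below is $\bM_{0,n+2}\to\bM_{0,n+1}$.

\begin{theorem}\label{thm:fibre}
The homotopy fibre $F$ of $\bM_\CC(\Gamma)\to\bM_\CC(\Gamma\setminus v)$ is a wedge of spheres. The number $w_j$ of spheres of dimension $j$ is given by
\[
\sum_{j\geq2}w_jt^{j-1}=1-\frac{P_\Gamma(-t)}{P_{\Gamma\setminus v}(-t)} .
\]
\end{theorem}

\begin{proof}
Put $X=\bM_\CC(\Gamma\setminus v)$ and $U=H_\bullet(\Omega X)$. By Corollary~\ref{cor:groups}, $U$ is torsion-free and generated in degree $1$. For a space over $X$, we mark its pullback to the based path space of $X$ with a hat. The loop space acts on these pullbacks, so their homology groups are $U$-modules.

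\emph{Step 1: boundary components.} Let $D_S\subset X$ be a boundary component. The tube $S$ contains a vertex $u$ adjacent to all others. So $(\Gamma\setminus v)/S$ is the induced subgraph on $u$ and the vertices outside $S$. The forgetful maps to this subgraph and to $\Gamma|_S$ give a retraction $X\to D_S$.

It follows that $\widehat D_S\to D_S$ is null-homotopic, and so the orbit map $\Omega X\to\widehat D_S$ has a homotopy section. Thus $H_\bullet(\widehat D_S)$ is torsion-free and is generated over $U$ by $H_0=\ZZ$.

\emph{Step 2: homology of the fibre.} Take the tower of Corollary~\ref{cor:forget}. We claim that $\widetilde H_\bullet(\widehat Y_i)$ is free of finite type over $\ZZ$ and is generated over $U$ in degree $2$. This is clear for $\widehat Y_0\simeq S^2$.

Let $Z\cong D_S$ be the centre of $Y_i\to Y_{i-1}$, and let $B\to Z$ be the exceptional $\PP^1$-bundle. By the Leray--Hirsch theorem, $H_\bullet(\widehat B)\to H_\bullet(\widehat Z)$ is onto, and its kernel is isomorphic to $H_{\bullet-2}(\widehat Z)$. This isomorphism is $U$-linear, because it is given by cap product with a class pulled back from $B$. The blow-up square is a homotopy pushout, and remains one after pulling back along the path fibration. So there is a long exact sequence of $U$-modules
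\[
\cdots\to H_{k-2}(\widehat Z)\to H_k(\widehat Y_i)\to H_k(\widehat Y_{i-1})\to H_{k-3}(\widehat Z)\to\cdots .
\]
The connecting map vanishes for $k=2$. By the inductive hypothesis it therefore vanishes in all degrees. The claim now follows from Step 1.

\emph{Step 3: spherical classes.} The forgetful map has a section, given by the divisor $D_e$ of any edge $e$ at $v$. So $F=\widehat Y_r$ is simply connected, and every class in $H_2(F)$ is spherical.

Let $x\in H_k(F)$ be spherical and let $\alpha\in U_1=\pi_1(\Omega X)$. Then $\alpha x$ is the image of the top class under a map $S^1\times S^k\to F$. This map is null-homotopic on $S^1\times\{\mathrm{pt}\}$, so it factors through the quotient $S^k\vee S^{k+1}$. Hence $\alpha x$ is spherical. Since $U$ is generated in degree $1$, Step 2 shows that all of $\widetilde H_\bullet(F)$ is spherical. Thus $F$ is a wedge of spheres.

Finally, the section gives $\Omega\bM_\CC(\Gamma)\simeq\Omega X\times\Omega F$. The Poincar\'e series of $\Omega F$ is $(1-\sum_j w_jt^{j-1})^{-1}$, and the formula follows from Theorem~\ref{thm:loops}.
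\end{proof}

\section{Homology growth of the real locus}\label{sec:real}
In this section all wonderful models are real. We write $b_k$ for Betti numbers over $\FF_2$.

\subsection{Walls and covers}
A \emph{manifold with walls} is a closed manifold $X$ with a finite family of closed hypersurfaces $D_a$ that have normal crossings. The walls of a wonderful model are its boundary components. Define the right-angled Coxeter group
\[
W_X=\langle\, s_a\mid s_a^2=1,\ \ s_as_b=s_bs_a\text{ if }D_a\cap D_b\neq\varnothing\,\rangle .
\]
There is a principal $W_X$-bundle on $X$ that is trivialised off the walls and has transition function $s_a$ across $D_a$. So every $W_X$-module defines a local system on $X$.

A homomorphism $\varphi\colon W_X\to Q$ to a finite $2$-group defines a cover $X_\varphi$ of degree $|Q|$. We do not require $\varphi$ to be onto. Put
\[
h_k(X,\varphi)=\frac{b_k(X_\varphi)}{|Q|},\qquad \beta_k(X)=\inf_\varphi h_k(X,\varphi).
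\]

\begin{defi}
A $d$-dimensional manifold with walls is \emph{concentrated} if $\beta_k(X)=0$ for all $k\neq d/2$.
\end{defi}

The next lemma is a form of the monotonicity of mod $p$ Betti numbers in $p$-towers~\cite{BLLS}.

\begin{lemma}\label{lem:mono}
Let $N\neq0$ be a finite-dimensional vector space over a field $\Bbbk$ of characteristic $2$, on which $W_X$ acts through $\varphi\colon W_X\to Q$. Then
\[
h_k(X,\varphi)\leq\frac{\dim H^k(X;N)}{\dim N}.
\]
\end{lemma}

\begin{proof}
The module $N\otimes\Bbbk[Q]$ is isomorphic to $\Bbbk[Q]^{\oplus\dim N}$. Since $Q$ is a $2$-group, $\Bbbk[Q]$ has a filtration with trivial quotients. So $N\otimes\Bbbk[Q]$ also has a filtration with $|Q|$ quotients isomorphic to $N$. Hence $\dim N\cdot b_k(X_\varphi)\leq|Q|\cdot\dim H^k(X;N)$.
\end{proof}

Say that $\varphi$ \emph{dominates} $\varphi'$ if $\varphi'$ factors through $\varphi$. In that case $h_k(X,\varphi)\leq h_k(X,\varphi')$ by the lemma. Any finite set of homomorphisms is dominated by their product. So $\beta_k(X)$ is a limit over a directed set, and finitely many such infima can be approximated at the same time.

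Two consequences will be used below.
\begin{itemize}
\item A concentrated manifold stays concentrated when a wall is added: send the new generator to $1$.
\item A product of concentrated manifolds is concentrated. This follows from the K\"unneth formula and the bound $h_k(X,\varphi)\leq b_k(X)$.
\end{itemize}

\subsection{Blow-ups}\label{sec:blowups}
Let $Z=D_a\cap D_b$ be a nonempty intersection of two walls of $Y$. Its walls are its nonempty intersections with the other walls of $Y$. The walls of the blow-up $Y'$ of $Y$ along $Z$ are the proper transforms and the exceptional hypersurface $D_0$.

\begin{lemma}\label{lem:blowup}
Assume that any two other walls that meet $Z$ and meet each other do so inside $Z$. Then
\[
\beta_k(Y')\leq\beta_k(Y)+\beta_{k-1}(Z).
\]
In particular, $Y'$ is concentrated if $Y$ and $Z$ are.
\end{lemma}

\begin{proof}
By the assumption there is a homomorphism $r\colon W_Y\to W_Z$ that fixes the generators of the walls of $Z$ and kills all others, including $s_a$ and $s_b$. Given $\varphi_Y$ on $W_Y$ and $\varphi_Z$ on $W_Z$, put $\varphi=(\varphi_Y,\varphi_Z\circ r)$, with target $Q$.

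The restriction of $Y_\varphi$ to $Z$ is a regular cover of $Z_{\varphi_Z}$ whose deck group is a $2$-group. The filtration argument of Lemma~\ref{lem:mono} gives
\[
b_{k-1}(Y_\varphi|_Z)\leq|Q|\,h_{k-1}(Z,\varphi_Z).
\]

Define $W_{Y'}\to W_Y$ by $s_0\mapsto s_as_b$ and $s_c\mapsto s_c$ for the other generators. Let $\varphi'$ be its composite with $\varphi$. Then $Y'_{\varphi'}$ is the blow-up of $Y_\varphi$ along $Y_\varphi|_Z$. The fibres of this blow-up are points and circles, so the Leray spectral sequence gives
\[
b_k(Y'_{\varphi'})\leq b_k(Y_\varphi)+b_{k-1}(Y_\varphi|_Z).
\]
Divide by $|Q|$ and pass to the infimum. For the last statement, note that $k-1=(\dim Z)/2$ exactly when $k=(\dim Y)/2$.
\end{proof}

\begin{theorem}\label{thm:reducible}
The real wonderful model of a reducible building set is concentrated. This applies to maximal building sets, to chordal graphs and to complete multipartite graphs.
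\end{theorem}

\begin{proof}
We use induction on $|E|$ and the tower of Proposition~\ref{prop:tower}. In rank one the model is a point.

First we show that $\bY(\G_0)$ is concentrated. If $e$ is not a coloop, it is the concentrated manifold $\bY(\G\setminus e)$ with an extra wall. Otherwise it is a circle bundle with two disjoint sections among its walls. Send their generators to the standard generators of the dihedral group of order $2^m$, and send all other generators to $1$. The resulting cover is a circle bundle over a double cover of $\bY(\G\setminus e)$. Its Betti numbers are bounded independently of $m$, so all $\beta_k$ vanish.

Each centre $Z_i$ is a product of concentrated manifolds. By Proposition~\ref{prop:tower}(iii), Lemma~\ref{lem:blowup} applies at every step of the tower. The examples are those of Proposition~\ref{prop:examples}.
\end{proof}

\subsection{Cutting along the walls}\label{sec:cut}
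We now compare a manifold with walls to the reflection groups of its tiles.

\subsubsection{Reflection manifolds}
Let $P$ be a simple polytope. Let $W_P$ be the right-angled Coxeter group with one generator for each facet, two generators commuting when the facets meet. For $x\in P$, let $W_x$ be the finite subgroup generated by the facets through $x$. A homomorphism $\varphi\colon W_P\to Q$ to a finite $2$-group is \emph{nondegenerate} if it is injective on every $W_x$. It then defines a closed manifold
\[
M(P,\varphi)=(P\times Q)\big/\big((x,q)\sim(x,\varphi(w)q),\ w\in W_x\big),
\]
whose walls are the preimages of the facets.

Fix a nondegenerate $\lambda\colon W_P\to A$ with $A$ elementary abelian. If $\varphi$ dominates $\lambda$, then the cover $M(P,\lambda)_\varphi=M(P,(\lambda,\varphi))$ consists of $|A|$ copies of $M(P,\varphi)$. So the limit
\[
\beta_k(P)=\lim_\varphi\frac{b_k(M(P,\varphi))}{|Q|}
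\]
exists, and $\beta_k(M(P,\lambda))=|A|\,\beta_k(P)$ for every such $\lambda$.

A simple polytope is \emph{flag} if pairwise intersecting facets have a common point. A \emph{$2$-truncated cube} is obtained from a cube by successively truncating faces of codimension two. By~\cite{Vol,BV}, every $2$-truncated cube is flag, its faces are $2$-truncated cubes, and every flag nestohedron is a $2$-truncated cube.

\begin{prop}\label{prop:cubes}
If $P$ is a $2$-truncated cube of dimension $d$, then $\beta_k(P)=0$ for $k\neq d/2$.
\end{prop}

\begin{proof}
We use induction on $d$, and then on the number of truncations. The case $d=0$ is trivial. For a cube with $d>0$, products of large dihedral groups give $M(P,\varphi)\cong(S^1)^d$ with $|Q|$ arbitrarily large.

Let $P'$ be obtained from $P$ by truncating the intersection $P_{ab}$ of two facets. Extend $\lambda$ to $P'$ by sending the new generator to $\lambda(s_as_b)$, and call the extension $\lambda'$. Then $M(P',\lambda')$ is the blow-up of $M(P,\lambda)$ along $D_a\cap D_b=M(P_{ab},\bar\lambda)$, where $\bar\lambda$ takes values in $A/\langle\lambda(s_a),\lambda(s_b)\rangle$. Since $P$ is flag, Lemma~\ref{lem:blowup} applies.
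\end{proof}

\subsubsection{The degeneration}
Let $p\colon X^+\to X$ be the manifold with corners obtained by cutting $X$ along all its walls. A point of $p^{-1}(x)$ is a local orthant at $x$.

\begin{defi}\label{def:convex}
We call $X$ \emph{convexly tiled} if the following conditions hold.
\begin{itemize}
\item The components $P_C$ of $X^+$, called chambers, are simple polytopes.
\item Each chamber has at most one facet over each wall.
\item Facets of a chamber have a common point whenever the corresponding walls intersect pairwise.
\end{itemize}
\end{defi}

\begin{theorem}\label{thm:cut}
If $X$ is convexly tiled, then for every $k$
\[
\beta_k(X)\leq\sum_C\beta_k(P_C).
\]
In particular, $X$ is concentrated if all its chambers are $2$-truncated cubes.
\end{theorem}

\begin{proof}
By convexity, the natural map $W_{P_C}\to W_X$ has a left inverse, which kills the other generators. So, given homomorphisms $\varphi_C$ on the groups $W_{P_C}$, there is a homomorphism $\varphi\colon W_X\to Q$ whose restrictions dominate them. We may assume that $\varphi$ also dominates the abelianisation. It therefore suffices to show, for every $\varphi$ dominating the abelianisation, that
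\begin{equation}\label{eq:cut}
\beta_k(X)\leq\sum_C\frac{b_k(M(P_C,\varphi))}{|Q|}.
\end{equation}

Put $N=\FF_2[Q]$, and let $y_a=1+\varphi(s_a)$ act on $N$ by left multiplication. Then $y_a^2=0$, and $y_a$ commutes with $y_b$ if $D_a$ meets $D_b$. For an orthant $o$ at a point of $D_a$, let $o^a$ be the adjacent orthant across $D_a$.

Define a constructible sheaf $\mathcal S\subset p_*(N[t])$ of $\FF_2[t]$-modules on $X$. Its stalk at $x$ consists of the functions $n\colon p^{-1}(x)\to N[t]$ such that
\begin{equation}\label{eq:sheaf}
t\,\bigl(n(o)+n(o^a)\bigr)=y_a\,n(o)\qquad\text{for all }o\in p^{-1}(x)\text{ and all walls }D_a\ni x .
\end{equation}
These conditions are preserved by restriction to nearby points, so they do define a subsheaf.

\emph{The generic fibre.} Over $\FF_2(t)$, equation~\eqref{eq:sheaf} reads $n(o^a)=u_a\,n(o)$, where $u_a=1+t^{-1}y_a$. The $u_a$ are involutions and satisfy the commutation relations of $W_X$. So $\mathcal S\otimes\FF_2(t)$ is the local system of the $W_X$-module $N_t=N\otimes\FF_2(t)$ on which $s_a$ acts by $u_a$.

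Let $J$ be the augmentation ideal of $\FF_2[Q]$, which is nilpotent. The $u_a$ lie in the group $1+J\otimes\FF_2(t)$, which is nilpotent and has exponent a power of $2$. Hence they generate a finite $2$-group. By Lemma~\ref{lem:mono},
\begin{equation}\label{eq:generic}
\beta_k(X)\leq\frac{\dim_{\FF_2(t)}H^k(X;\mathcal S\otimes\FF_2(t))}{|Q|}.
\end{equation}

\emph{The special fibre.} The stalk $\mathcal S_x$ is the kernel of a map of finite free $\FF_2[t]$-modules. So it is a direct summand of $N[t]^{p^{-1}(x)}$, and by the previous step its rank is $|Q|$. Thus $\mathcal S_x/t$ is a subspace of $N^{p^{-1}(x)}$ of dimension $|Q|$.

Suppose that $x$ lies on $m$ walls. Their generators span a subgroup $Q_x\cong(\ZZ/2)^m$ of $Q$. Setting $t=0$ in~\eqref{eq:sheaf} shows that $\mathcal S_x/t$ consists of functions with values in the invariants $N^{Q_x}$. There are $2^m$ orthants at $x$, and $\dim N^{Q_x}=|Q|/2^m$. So the space of all such functions also has dimension $|Q|$, and it equals $\mathcal S_x/t$.

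Therefore $\mathcal S/t=p_*\mathcal R$, where $\mathcal R$ is the subsheaf of the constant sheaf $N$ on $X^+$ whose stalk at $o$ is $N^{Q_{p(o)}}$. On each chamber, $\mathcal R$ is the direct image of the constant sheaf $\FF_2$ under $M(P_C,\varphi)\to P_C$. Both this map and $p$ are finite, so
\begin{equation}\label{eq:special}
\dim H^k(X;\mathcal S/t)=\sum_C b_k(M(P_C,\varphi)).
\end{equation}

Choose a triangulation of $X$ compatible with the walls. The cellular cochains of $\mathcal S$ form a finite complex of finite free $\FF_2[t]$-modules. The cohomology of such a complex has no larger dimension at the generic point than at $t=0$. Combining~\eqref{eq:generic} and~\eqref{eq:special} gives~\eqref{eq:cut}. The last statement follows from Proposition~\ref{prop:cubes}.
\end{proof}

\subsection{The Singer conjecture}\label{sec:singer}
We recall the tiling of a real wonderful model; see~\cite{DJS,Gai,MPP}, and~\cite{Gal} for graphs. There is one simple polytope $P_C$ for each pair $\pm C$ of opposite chambers of the arrangement. Say that a flat $F$ \emph{supports a face} of $C$ if $\overline C\cap H_F$ spans $H_F$. The faces of $P_C$ correspond to the nested sets $\sigma$ such that the join of every subset of $\sigma$ supports a face of $C$.

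If $C$ is simplicial, with set of walls $\Sigma\subset E$, then $P_C$ is the nestohedron whose building set consists of the subsets of $\Sigma$ that span a member of $\G$. For the minimal model of an irreducible finite Coxeter group this is the graph associahedron of the Coxeter diagram, which is flag.

\begin{lemma}\label{lem:convex}
The following real models are convexly tiled:
\begin{itemize}
\item[(a)] $\bM_\RR(\Gamma)$, for a connected chordal graph $\Gamma$;
\item[(b)] the maximal model of any arrangement;
\item[(c)] any model of a simplicial arrangement with flag chambers.
\end{itemize}
\end{lemma}

\begin{proof}
Only the last condition of Definition~\ref{def:convex} needs proof. In case (b), pairwise nested flats form a chain, so taking joins gives nothing new. In case (c), two facets over intersecting walls are nested in the building set of the nestohedron. So they meet, and flagness finishes the argument.

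In case (a), a chamber of the arrangement is an acyclic orientation of $\Gamma$. A union of disjoint tubes supports a face exactly when contracting these tubes leaves the orientation acyclic. So let $S_1,\dots,S_r$ be vertex-disjoint tubes, each of which can be contracted in this way. We must show that they can be contracted simultaneously.

Call an edge \emph{inner} if both its ends lie in one $S_i$. Call a cycle of $\Gamma$, with a chosen direction, \emph{bad} if it has an edge that is not inner, and it traverses all such edges along their orientation. The contraction has a directed cycle exactly when $\Gamma$ has a bad cycle.

Suppose that a bad cycle exists, and take a shortest one. A chord would split it into two shorter cycles, which traverse the chord in opposite directions. If the chord is inner, at least one of them is bad. If it is not inner, the one that traverses it along its orientation is bad. So there is no chord, and the cycle is a triangle because $\Gamma$ is chordal. All inner edges of a triangle belong to a single $S_i$. Hence the triangle is a directed cycle of $\Gamma$, or it gives a directed cycle after contracting only $S_i$. Both are impossible.
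\end{proof}

The next proposition is standard: asphericity is due to~\cite{DJS}, and the embedding is the argument for special cube complexes~\cite{HW}. For $\bM_{0,n}(\RR)$, an embedding in a right-angled Coxeter group was given by Mostovoy~\cite{Mos}.

\begin{prop}\label{prop:embed}
A connected, convexly tiled manifold $X$ is aspherical. The monodromy $\pi_1(X)\to W_X$ is injective, and $W_X$ is residually a finite $2$-group.
\end{prop}

\begin{proof}
The cell structure dual to the tiling is cubical. Its vertex links are dual to the chambers, which are flag. By Gromov's criterion $X$ is nonpositively curved, and hence aspherical.

A loop is represented by a closed path of adjacent chambers, and its monodromy is the word of walls that it crosses. If this word is trivial in $W_X$, it can be reduced to the empty word by deleting subwords $s_as_a$ and by exchanging adjacent commuting letters~\cite[Ch.~3]{Davis}. A subword $s_as_a$ is a backtrack, because a chamber has at most one facet over $D_a$. Two adjacent commuting letters correspond to two facets of the middle chamber, and these facets meet by convexity. So the exchange is a homotopy across a square. The loop is therefore contractible.

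Finally, $\FF_2[W_X]$ is generated by the elements $1+s_a$ subject to homogeneous quadratic relations. So the powers of its augmentation ideal $I$ intersect in zero, and the finite $2$-groups $(1+I)/(1+I^m)$ separate the elements of $W_X$.
\end{proof}

\begin{theorem}\label{thm:singer}
Let $X$ be one of the manifolds in Lemma~\ref{lem:convex}, and let $d=\dim X$. Then $X$ is aspherical. It has a residual tower of regular covers $X_i$ of $2$-power degree with $b_k(X_i)/\deg(X_i\to X)\to0$ for all $k\neq d/2$. Consequently
\[
b^{(2)}_k(X)=\begin{cases}(-1)^k\chi(X),&k=d/2,\\ 0,&k\neq d/2.\end{cases}
\]
\end{theorem}

\begin{proof}
The manifold $X$ is concentrated: by Theorem~\ref{thm:reducible} in cases (a) and (b), and by Theorem~\ref{thm:cut} in case (c).

By Proposition~\ref{prop:embed} it is aspherical, and we can choose homomorphisms $\varphi_i$, each dominating the previous one, whose kernels intersect trivially and for which $h_k(X,\varphi_i)\to\beta_k(X)$ for all $k$. The cover $X_{\varphi_i}$ is a disjoint union of copies of a connected regular cover $X_i$. By injectivity of the monodromy, the $X_i$ form a residual tower.

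L\"uck's approximation theorem~\cite{Luck} says that $b_k^{(2)}(X)$ is the limit of the normalised rational Betti numbers of such a tower. Rational Betti numbers are at most those over $\FF_2$. So $b^{(2)}_k(X)\leq\beta_k(X)=0$ for $k\neq d/2$. The remaining value follows from $\chi(X)=\sum_k(-1)^kb^{(2)}_k(X)$.
\end{proof}

\subsection{Graphs and cactus groups}
The cactus group of an irreducible finite Coxeter group contains the fundamental group of the minimal real model as a subgroup of finite index~\cite{DJS2}, and the cactus group of a reducible Coxeter group is the product of those of its factors. So Theorem~\ref{thm:singer}(c) and the K\"unneth formula compute the $L^2$-Betti numbers of all these groups from Euler characteristics. In type $A$ one obtains the cactus group $J_n$, in which $\pi_1(\bM_{0,n+1}(\RR))$ has index $n!$~\cite{DJS2,HK}.

\begin{corollary}\label{cor:cactus}
Let $\Gamma$ be a connected chordal graph with $n\geq2$ vertices. If $n$ is odd, all $L^2$-Betti numbers of $\bM_\RR(\Gamma)$ and of $J_n$ vanish. If $n=2m+2$, they vanish outside degree $m$, and
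\[
b_m^{(2)}(\bM_\RR(\Gamma))=(-1)^mP_\Gamma(-1),\qquad
b^{(2)}_m(J_{2m+2})=\frac{1}{2^{2m+1}(m+1)}\binom{2m}{m}.
\]
\end{corollary}

\begin{proof}
The manifold $\bM_\RR(\Gamma)$ has dimension $n-2$. Its Betti numbers over $\FF_2$ are the coefficients of $P_\Gamma$ (see~\cite[\S5]{KL}), so its Euler characteristic is $P_\Gamma(-1)$. For complete graphs, the Hilbert series of~\cite[\S5]{KL} at $q=1$ gives
\[
1+t+\sum_{n\geq2}\chi(\bM_{0,n+1}(\RR))\frac{t^n}{n!}=t+\sqrt{1+t^2}.
\]
Since $L^2$-Betti numbers are multiplied by the index on passing to a subgroup of finite index,
$b^{(2)}_m(J_{2m+2})=(-1)^m\binom{1/2}{m+1}$, which is the stated number.
\end{proof}

\begin{remark}
Lemma~\ref{lem:convex} fails for the complete multipartite graph $\K_{(2,2)}$. In the orientation $1\to2\leftarrow3\to4\leftarrow1$, each of the edges $\{1,2\}$ and $\{3,4\}$ can be contracted, but they cannot be contracted together. This is why Theorem~\ref{thm:reducible} does not give $L^2$-Betti numbers for all modular compactifications. By the proof of Theorem~\ref{thm:singer}, it would be enough to know that their fundamental groups are residually finite $2$-groups.
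\end{remark}

\end{document}
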